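\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\tef}{transcendental entire function}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Completely invariant domains and the structure of the Fatou set]{Completely invariant domains and the structure of the Fatou set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{30D05, 37F10}

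\begin{abstract}
The Julia set and the escaping set of a transcendental entire function are each either connected or have infinitely many components. The same would hold for the Fatou set by Baker's assertion of 1970 that there is at most one completely invariant Fatou component. However, his proof has a gap, and Rempe-Gillen and Sixsmith showed that the topological statement behind it fails, both for a function of order one and for a function in the Eremenko--Lyubich class. Here we prove Baker's assertion for all functions of finite order and for all functions that are bounded on a curve tending to infinity, which includes the whole Eremenko--Lyubich class. For these functions we also show that a completely invariant attracting or parabolic basin is the only such basin. The main step is a dynamical estimate which shows that one basin can wind only a bounded number of times around another.
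\end{abstract}

\maketitle

\section{Introduction}

Throughout, $f$ is a {\tef} with iterates $f^n$, $n\in\N$. We write $F(f)$ for its {\it Fatou set}, where the iterates locally form a normal family, $J(f)=\C\setminus F(f)$ for its {\it Julia set}, and
\[
I(f)=\{z: f^n(z)\to\infty\}
\]
for its {\it escaping set}. The standard facts about these sets that we use are in \cite{Ber93}. All three are {\it completely invariant}, that is, they satisfy $f^{-1}(X)=X$.

How many components can a completely invariant set have? The Julia set is either connected or has uncountably many components \cite{BD00}, and the escaping set is either connected or has infinitely many \cite{RS11}. Rippon and Stallard \cite{RS19} asked whether the stronger dichotomy also holds for $I(f)$ and for the fast escaping set, and obtained substantial partial results. Their work was motivated by Eremenko's conjecture on the components of $I(f)$, which has since been disproved \cite{MRW}; see \cite{BR} for a survey.

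The oldest problem of this kind concerns the Fatou set. If $F(f)$ has only finitely many components, then each of them is completely invariant under some iterate of~$f$. In 1970, Baker \cite{B70} stated that a {\tef} has at most one completely invariant Fatou component. In 2016, Duval found a gap in the proof, and Rempe-Gillen and Sixsmith \cite{RGS} then showed that Baker's topological argument cannot be repaired:
\begin{itemize}
\item for $f(z)=e^z+z$, there are infinitely many disjoint simply connected domains each of which has connected preimage;
\item the same is true for some $f$ in the {\it Eremenko--Lyubich class} $\B$, which consists of the functions whose set of singular values is bounded.
\end{itemize}
In the positive direction, they showed that Baker's statement is correct if $f$ has finitely many singular values or an omitted value. It is also correct under various conditions on the components themselves, for example if $\infty$ is accessible from one of them or if they have a common accessible boundary point \cite[Theorem~1.3 and Corollary~1.4]{RGS}. The general problem is recorded as open in \cite{RGS} and \cite{Ere}. (The preprint \cite{DS} proposes a way to complete Baker's argument; we make no use of it.)

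We prove Baker's statement for the two classes of entire functions that are most often studied, namely the class $\B$ and the functions of finite order. In fact, it is enough that $f$ satisfies one of the following conditions, in which $M(r,f)=\max_{|z|=r}|f(z)|$:
\begin{itemize}
\item[(B)] $f$ is bounded on some curve that tends to $\infty$;
\item[(G)] $\log\log M(r,f)=O((\log r)^{\alpha})$ as $r\to\infty$, for some $\alpha<2$.
\end{itemize}
Condition (B) holds for every $f\in\B$, see \cite{EL92}, and for every $f$ with a finite asymptotic value. Condition (G) holds for every $f$ of finite order.

\begin{theorem}\label{main}
Let $f$ be a {\tef} that satisfies {\rm(B)} or {\rm(G)}. Then $f$ has at most one completely invariant Fatou component. More generally, at most one Fatou component of $f$ is completely invariant under some iterate of~$f$.
\end{theorem}

This gives the dichotomy for the Fatou set.

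\begin{corollary}\label{count}
Let $f$ be a {\tef} that satisfies {\rm(B)} or {\rm(G)}. Then $F(f)$ is empty, or is connected, or has infinitely many components. The same is true of every completely invariant union of Fatou components.
\end{corollary}

{\it Remarks}\; 1. The two examples from \cite{RGS} listed above satisfy (G) and (B), respectively. So Theorem~\ref{main} has no purely topological counterpart, and the invariance of the components has to be used.

2. We make no claim about functions that satisfy neither (B) nor (G).

By a {\it basin} we mean a periodic Fatou component that is attracting or parabolic. We deduce Theorem~\ref{main} from the next result, in which only one component is assumed to be completely invariant. A statement of this type appears in \cite{B75}, but its proof relies on the argument of \cite{B70}.

\begin{theorem}\label{basins}
Let $f$ be a {\tef} that satisfies {\rm(B)} or {\rm(G)}. If a basin of $f$ is completely invariant under some iterate of $f$, then it is the only basin of~$f$.
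\end{theorem}

The proof is based on winding numbers. Periodic Fatou components are simply connected \cite{B84}. So if $U$ and $V$ are two of them and $b\in V$, then $\arg(z-b)$ has a continuous branch on~$U$. We show that Baker's argument, applied with care, proves the following: if $U$ is completely invariant and $V$ is a basin, then this branch is unbounded on some bounded part of~$U$. Our main work is to rule out such behaviour.

\begin{theorem}\label{winding}
Let $f$ be a {\tef} that satisfies {\rm(B)} or {\rm(G)}. Let $U$ and $V$ be distinct basins of $f$, with $U$ unbounded, and let $b\in V$. Then a continuous branch of $\arg(z-b)$ on $U$ is bounded on every bounded subset of~$U$.
\end{theorem}

The idea is that the image of a spiral around $V$ is a spiral with at least twice as many turns, so a forward invariant part of $U$ cannot contain a spiral with very many turns. The difficulty is that the ends of the image spiral may lie much further out than those of the original one. We overcome this by comparing spirals with level curves of $f$. Under (B), a single unbounded level curve is enough. Otherwise the level curves are closed, and we use a sequence of them. We show that they enclose many zeros and that, under (G), they cannot themselves wind much.

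The paper is organised as follows. Section~\ref{baker} contains the corrected form of Baker's argument. In Section~\ref{arcs} we state an inequality between the winding of an arc and that of its image, and prove it when there is an unbounded level curve. The remaining case is treated in Section~\ref{closed}. These two sections involve no dynamics. Theorem~\ref{winding} is proved in Section~\ref{windingproof}, and the other results in Section~\ref{mainproof}. Section~\ref{questions} lists some questions.

We write $D(a,r)$ for the open disc with centre $a$ and radius $r$, and $\Delta_\gamma\arg g$ for the change in the argument of a function $g$ along a path~$\gamma$.

\section{Completely invariant components must wind}\label{baker}

In this section $h$ is an arbitrary {\tef}; later it will be an iterate of~$f$. We need three classical results.

\begin{itemize}
\item {\it The Gross star theorem} \cite[Chapter~XI]{Nev}. A branch of $h^{-1}$ defined near a point can be continued analytically along almost every ray from that point. By using a chain of discs, we deduce that finitely many branches at a point of a domain can be continued simultaneously along a polygonal path in the domain that ends in any given open subset of it.
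\item {\it Heins' theorem} \cite{Heins}; see \cite[Proposition~2.8]{BFR}. If $V$ is a simply connected domain and $V'$ is a component of $h^{-1}(V)$, then $h:V'\to V$ either is proper or takes every value in $V$, with at most one exception, infinitely often.
\item {\it Janiszewski's theorem} \cite{New}. If two compact subsets of the sphere have connected intersection and neither separates two given points, then their union does not separate these points.
\end{itemize}

Suppose that $V$ is an invariant Fatou component on which $h$ is not injective, for example an invariant basin. By Heins' theorem, all but finitely many points of $V$ have at least two preimages in~$V$. Hence
\begin{equation}\label{valence}
\#\big(h^{-n}(b)\cap V\big)\ge 2^n\quad\text{for all } n\in\N,
\end{equation}
for all but countably many $b\in V$.

We also note that the choice of $b\in V$ in Theorem~\ref{winding} is immaterial. Indeed, if $b$ and $b'$ are joined by a polygonal arc in $V$, then $\arg((z-b)/(z-b'))$ has a bounded branch on the complement of this arc.

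The next lemma is Baker's argument \cite{B70}, with the possibility that he overlooked as its conclusion; compare the proof of \cite[Theorem~1.3]{RGS}.

\begin{lemma}\label{surround}
Let $U$ and $V$ be distinct Fatou components of $h$ such that $h^{-1}(U)=U$, $h(V)\subset V$ and $h$ is not injective on~$V$. Let $L_0\subset V$ be compact and let $\zeta\in\partial V$. Then, for every sufficiently small disc $B$ centred at $\zeta$, there is a Jordan curve that surrounds $L_0$ and consists of an arc in $U$ and a line segment in~$B$.
\end{lemma}

\begin{proof}
Take an arc $\tau\subset V$ whose endpoints are distinct non-critical points with the same image. Let $L_1\subset V$ be a closed Jordan domain whose interior contains $L_0\cup h(\tau)$, and let $B$ be so small that $\ol B\cap L_1=\emptyset$. The disc $B$ meets $U$, since $\partial U=J(h)$ by complete invariance.

Follow an arc in $V$ from $L_1$ until it first meets $\ol B$, and take a small disc $B'$ centred at this point, with $\ol{B'}\subset V\setminus L_1$. Joining $L_1$ to $\ol{B'}$ by a thin strip, we obtain a closed Jordan domain $L\subset V$ such that $L_1\subset L$ and $L\cap B=\ol{B'}\cap B$.

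The endpoints of $\tau$ determine two branches of $h^{-1}$. By the Gross star theorem, we can continue both of them along a path in $L$ to a point of $B'\cap B$, and then along a segment to a point $u\in U\cap B$. Let $v$ be the point where this segment leaves $\ol{B'}$, and put $q=[v,u]$, so that $q\cap L=\{v\}$. The two branches take $q$ to arcs that start at distinct points $v_1$ and $v_2$, and these points are joined by a path in $h^{-1}(L)$. The other ends of these arcs lie in $h^{-1}(U)=U$, so they can be joined by an arc in~$U$. Let $K\subset U$ be a closed polygonal Jordan domain that contains the image of this arc, and put $Y=K\cup q$. Then $v_1$ and $v_2$ are also joined by a path in $h^{-1}(Y)$.

Since $L\cap Y=\{v\}$ and $h^{-1}(v)$ is discrete, there is a Jordan curve made up of an arc in $h^{-1}(L)$ and an arc in $h^{-1}(Y)$, both non-degenerate. Let $\Omega$ be its inside.

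We claim that the connected set $L\setminus\{v\}$ lies in a bounded complementary component of~$Y$. Suppose not, and let $\widehat Y$ be the union of $Y$ and its bounded complementary components. Then $L\cap\widehat Y=\{v\}$, so $L\cup\widehat Y$ has connected complement, by Janiszewski's theorem. As $h$ is open, it follows that $h(\Omega)\subset L\cup\widehat Y$. The set $\Omega\setminus h^{-1}(v)$ is connected, so $h(\ol\Omega)$ lies either in $L$ or in $\widehat Y$. But then $h$ maps one of the two arcs of $\partial\Omega$ to the point $v$, which is impossible. This proves the claim.

The set $q\setminus K$ consists of a segment that starts at $v$, whose union with $K$ does not separate the plane, and finitely many segments with both ends on $\partial K$. By Janiszewski's theorem again, the union of $K$ and one of the latter segments separates $L$ from~$\infty$. This segment, together with an arc in $K$ that joins its ends, is the required curve.
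\end{proof}

\begin{proposition}\label{mustwind}
Let $h$, $U$ and $V$ be as in Lemma~\ref{surround}. Then
\begin{itemize}
\item[(a)] $V$ is not a Baker domain;
\item[(b)] if $b\in V$, then a continuous branch $\varphi$ of $\arg(z-b)$ on $U$ is unbounded on some bounded subset of~$U$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) A Baker domain contains a curve that tends to~$\infty$. If $V$ contained such a curve, then we could apply Lemma~\ref{surround} with $L_0$ its initial point and $B$ disjoint from it. The resulting Jordan curve would surround the initial point without meeting the curve, which is impossible.

(b) We may assume that $b$ satisfies \eqref{valence}. Fix a disc $D_0$, centred at a point of $\partial V$, that does not contain~$b$. Let $n\in\N$. There is a branch of $h^{-n}$ that maps some point of $V\cap D_0$ into $V$, and we can continue it along a segment from this point to a point of $U\cap D_0$. The first point of $\partial V$ on this segment is mapped by the branch to a point $\zeta\in\partial V$, and $h^n(\zeta)\in D_0$.

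Apply Lemma~\ref{surround} with $L_0$ a set of $2^n$ points of $h^{-n}(b)\cap V$, and with $B$ so small that $h^n(B)\subset D_0$. By the argument principle, $\arg(h^n-b)$ changes by at least $2\pi\cdot2^n$ around the Jordan curve, and the segment in $B$ contributes less than~$\pi$ in absolute value. The image under $h^n$ of the remaining arc lies in $U$ and has both ends in~$D_0$. So $\varphi$ takes two values on $U\cap D_0$ that differ by at least $2^{n+1}\pi-\pi$, and $n$ was arbitrary.
\end{proof}

\section{The winding of an arc and of its image}\label{arcs}

In this section and the next, $g$ is a {\tef} with infinitely many zeros, and $M(r)=M(r,g)$. If $\gamma$ is an arc that avoids the zeros of $g$, then we put
\[
W_\gamma(R)=\sup\,|\Delta_{\gamma'}\arg g|,
\]
where the supremum is over all subarcs $\gamma'$ of $\gamma$ such that $|g|\le R$ at {\it both ends} of~$\gamma'$. (If there are none, then $W_\gamma(R)=0$.) We consider two cases.
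\begin{itemize}
\item[(i)] For some $R>0$, the set $\{z:|g(z)|<R\}$ has an unbounded component.
\item[(ii)] Case (i) does not occur, $g$ satisfies (G) with $1\le\alpha<2$, and there are constants $c_0,\rho_0>0$ with the following property:
\begin{itemize}
\item[(L)] for every large $s$ there is a connected set, on which $|g|\le s$, that meets both $D(0,\rho_0)$ and $\{z:|z|\ge c_0s\}$.
\end{itemize}
\end{itemize}

\begin{proposition}\label{key}
Suppose that {\rm(i)} or {\rm(ii)} holds, and let $\eps>0$. Then there exist a bounded Jordan domain $G$, which can be chosen to contain any given disc about~$0$, a constant $C$, and a non-decreasing function $\omega:(0,\infty)\to[1,\infty)$ with the following property. If $\gamma$ is a polygonal arc that starts on $\partial G$, otherwise lies outside $\ol G$, avoids the zeros of $g$ and ends at $x$, then
\begin{equation}\label{keyineq}
|\Delta_\gamma\arg z|\le \eps\,\sup_{R>0}\frac{W_\gamma(R)}{\omega(R)}+C\omega(|x|).
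\end{equation}
In case {\rm(ii)} we can take $\omega(r)=(\log(e+r))^{\kappa}$, for any $\kappa\in(\alpha,2)$.
\end{proposition}

We work in the logarithmic coordinate $w=\log z$. A {\it lift} always means a lift under the exponential map, and we put $\hat g(w)=g(e^w)$.

Let $G$ be a bounded Jordan domain with analytic boundary that contains~$0$. Suppose that $g$ has $N$ zeros in $G$ and none on $\partial G$. Then $\Gamma=\exp^{-1}(\partial G)$ is a $2\pi i$-periodic curve, which we orient upwards; the words `above' and `below' for points of $\Gamma$ refer to this orientation. To the right of $\Gamma$ lies the domain $H=\exp^{-1}(\C\setminus\ol G)$. A continuous branch $\Theta$ of $\arg\hat g$ on $\Gamma$ satisfies
\begin{equation}\label{period}
\Theta(w+2\pi i)=\Theta(w)+2\pi N.
\end{equation}

The following lemma says that curves on which $\arg g$ is monotonic act as barriers.

\begin{lemma}\label{barrier}
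Let $G$ be as above, let $R\ge\max_{\partial G}|g|$, and let $\gamma$ be an arc as in Proposition~\ref{key}, with a lift $\wt\gamma$ that starts at $u\in\Gamma$. Let $\delta$ be a simple curve that starts at $v\in\Gamma$ and otherwise lies in $H$, and on which $0<|\hat g|\le R$. Suppose that either
\begin{itemize}
\item $v$ is above $u$, $\;\Theta(v)-\Theta(u)>W_\gamma(R)$, and $\arg\hat g$ is non-decreasing along $\delta$; or
\item $v$ is below $u$, $\;\Theta(u)-\Theta(v)>W_\gamma(R)$, and $\arg\hat g$ is non-increasing along $\delta$.
\end{itemize}
Then $\wt\gamma$ does not meet $\delta$.
\end{lemma}

\begin{proof}
We treat the first case; the second is symmetric. Suppose that $\wt\gamma$ meets $\delta$, and let $w$ be the first point at which it does so. Let $\gamma'$ and $\delta'$ be the parts of $\wt\gamma$ and $\delta$ up to~$w$. Following $\gamma'$, then $\delta'$ backwards, and then $\Gamma$ from $v$ down to $u$, we obtain a Jordan curve. It is positively oriented, because its inside lies in~$H$. The argument principle for the entire function $\hat g$ gives
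\[
0\le\Delta_{\gamma'}\arg\hat g-\Delta_{\delta'}\arg\hat g-(\Theta(v)-\Theta(u)).
\]
Now $\Delta_{\delta'}\arg\hat g\ge0$, and $\Delta_{\gamma'}\arg\hat g\le W_\gamma(R)$ since $|\hat g|\le R$ at $u$ and at~$w$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key} in case {\rm(i)}]
By increasing $R$, we can assume that $g$ has no critical value of modulus~$R$. By the maximum principle, the boundary of an unbounded component of $\{|g|<R\}$ contains no closed curve. So it contains a simple curve that tends to $\infty$ in both directions, on which $|g|=R$ and $\arg g$ is strictly monotonic.

Let $G=D(0,\rho)$, where $\rho$ is so large that $G$ meets this curve and contains $N>1/\eps$ zeros of $g$, and where $g$ has no zeros on $\partial G$. The two ends of the level curve give curves $\delta^+$ and $\delta^-$ from $\partial G$ to $\infty$, otherwise outside $\ol G$, with $\arg g$ increasing along $\delta^+$ and decreasing along~$\delta^-$. Let $\omega_1(r)$ be the largest value of $|\Delta\arg z|$ along an initial subarc of $\delta^+$ or $\delta^-$ that ends in $\ol{D(0,r)}$. This is finite for each $r\ge\rho$. Put $R_1=\max\{R,M(\rho),\rho\}$.

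Let $\wt\gamma$ be a lift of $\gamma$, from $u$ to~$\wt x$. By \eqref{period}, the function $\Theta(w)-N\im w$ is bounded on the vertical line~$\Gamma$. So, by Lemma~\ref{barrier}, there is a lift of $\delta^+$ that does not meet $\wt\gamma$ and starts at a point $v$ with
\[
0<\im v-\im u\le W_\gamma(R_1)/N+C_1,
\]
where $C_1$ does not depend on~$\gamma$. This lift separates the half-plane $\ol H$. If we had $\im\wt x>\im v+\omega_1(|x|)$, then the horizontal segment from $\wt x$ to $\Gamma$ would not meet the lift. Together with $\wt\gamma$, this segment would join the two sides of the lift, which is impossible. Hence
\[
\Delta_\gamma\arg z=\im\wt x-\im u\le\eps W_\gamma(R_1)+C_1+\omega_1(|x|).
\]
Using $\delta^-$, we get the same bound for $-\Delta_\gamma\arg z$. So \eqref{keyineq} holds with $\omega(r)=1$ for $r\le R_1$ and $\omega(r)=1+\omega_1(r)$ for $r>R_1$.
\end{proof}

\section{The case of closed level curves}\label{closed}

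We now assume that (ii) holds. We call $R>\max\{1,|g(0)|\}$ {\it regular} if $g$ has no critical value of modulus~$R$; this excludes only countably many values. For regular $R$, let $G(R)$ be the component of $\{|g|<R\}$ that contains~$0$. It is a bounded Jordan domain with analytic boundary, and $g:G(R)\to D(0,R)$ is a proper map, whose degree we denote by $N(R)$. Note that $\ol{D(0,r)}\subset G(R)$ if $M(r)<R$. We put $\Gamma(R)=\exp^{-1}(\partial G(R))$, and observe that $\arg\hat g$ is strictly increasing along $\Gamma(R)$.

We use the hyperbolic metric of curvature $-1$. By Koebe's theorem, its density in a simply connected domain $\Omega$ satisfies
\begin{equation}\label{koebe}
\lambda_\Omega(z)\ge\frac{1}{2\dist(z,\partial\Omega)}.
\end{equation}

Our first lemma is the only place where (L) is used. It is important that the exponent in it is larger than~$1$.

\begin{lemma}\label{zeros}
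There is a constant $c>0$ such that $N(R)\ge c(\log R)^2$ for all large regular~$R$.
\end{lemma}

\begin{proof}
Put $s_0=\dist(0,\partial G(R))$. Then $M(s_0)=R$, so $\log s_0=o(\log R)$ because $g$ is transcendental. Put $t(z)=\log(|z|+s_0)$. Since $\dist(z,\partial G(R))\le|z|+s_0$, it follows from \eqref{koebe} that the hyperbolic distance $d$ in $G(R)$ satisfies $d(z,a)\ge\frac12|t(z)-t(a)|$. The Green function of $G(R)$ is $\log\coth(d/2)$. Therefore
\begin{equation}\label{green}
\log\frac{R}{|g(z)|}\le\sum_a\log\coth\frac{|t(z)-t(a)|}{4},\qquad z\in G(R),
\end{equation}
where $a$ runs through the $N(R)$ zeros of $g$ in $G(R)$.

For large $R$, the connected set given by (L) with $s=\sqrt R$ lies in $G(R)$. On this set the left-hand side of \eqref{green} is at least $\frac12\log R$, and $t(z)$ takes every value in an interval of length $(\frac12-o(1))\log R$. Integrating over this interval, we obtain
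\[
\left(\tfrac14-o(1)\right)(\log R)^2\le N(R)\int_{-\infty}^{\infty}\log\coth\frac{|t|}{4}\,dt=\pi^2N(R).\qedhere
\]
\end{proof}

In the next two lemmas, $q$ is the segment from $0$ to a point of modulus $r\ge1$. The lifts of $q\setminus\{0\}$ are horizontal half-lines, which we call the lifts of~$q$. First we use a length--area argument to join two level curves by an arc that winds little relative to~$q$.

\begin{lemma}\label{gradient}
Let $R<R'$ be regular, with $D(0,1)\subset G(R)$ and $\log R'\le N(R)$. Then there is an arc $\sigma$ from $\partial G(R)$ to $\partial G(R')$, otherwise in $G(R')\setminus\ol{G(R)}$, on which $g\ne0$ and $\arg g$ is constant, and such that each lift of $\sigma$ meets at most $1+2\sqrt{\log2r}$ lifts of~$q$.
\end{lemma}

\begin{proof}
Parametrise $\partial G(R)$ by $t=\arg g\in[0,2\pi N(R))$. For all but finitely many $t$, the branch of $g^{-1}$ at the point with parameter $t$ can be continued along the segment from $Re^{it}$ to $R'e^{it}$. This gives pairwise disjoint arcs $\sigma_t$ from $\partial G(R)$ to $\partial G(R')$, on which $\arg g$ is constant. They are the images of the horizontal segments of a rectangle, of width $\log(R'/R)$ and height $2\pi N(R)$, under an injective conformal map that is defined off finitely many of these segments.

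Let $l(t)$ be the length of $\sigma_t\cap\{1\le|z|\le2r\}$ in the metric $|dz|/|z|$. This annulus has area $2\pi\log2r$ in that metric, so the Cauchy--Schwarz inequality gives
\[
\int_0^{2\pi N(R)}l(t)^2\,dt\le2\pi\log(R'/R)\log 2r\le2\pi N(R)\log2r.
\]
So $l(t)\le\sqrt{\log2r}$ for some~$t$. To pass from one lift of $q$ to another, a lift of $\sigma_t$ must travel a distance at least $\log2$ within $\{0\le\re w\le\log2r\}$. The result follows.
\end{proof}

Next we show that a suitably chosen level curve also winds little relative to~$q$. The argument is in the spirit of Ahlfors' spiral theorem; see \cite[Chapter~8]{Hay}. We say that $w,w'\in\Gamma(R)$ are {\it $k$ periods apart} if $k$ is the largest integer such that, after interchanging the points if necessary, $w'$ is equal to or above $w+2\pi ik$.

\begin{lemma}\label{ridge}
Let $R$ be regular and $\eta>0$. Suppose that $|g|$, as a function on $q$, has no critical value in $[R,Re^\eta]$. If two distinct points of $\Gamma(R)$ lie on the same lift of $q$ and are $k$ periods apart, then
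\[
k\le C_0\left(1+\log^+\frac{\log M(r)}{\eta}\right),
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
We may assume that $k\ge6$. Write $\Gamma=\Gamma(R)$ and $\psi=\log(|\hat g|/R)$. The function $\psi$ is subharmonic, vanishes on $\Gamma$, and is at most $\log M(r)$ on $\{\re w\le\log r\}$.

Let $w$ and $w'$ be the two points, with $w'$ above~$w$. The arc of $\Gamma$ from $w$ to $w'-2\pi ik$ is shorter than one period, so it is disjoint from its translates by non-zero multiples of $2\pi i$. We can label the lifts of $q$ as $q_m=q_0+2\pi im$ in such a way that this arc joins $q_k$ to~$q_0$. Choose a subarc $\Lambda$ that joins these two half-lines and meets them only at its ends. The arc $\Lambda$ and the parts of $q_0$ and $q_k$ to the left of its ends bound a domain $\Omega$ on which $\re w$ is bounded above. By the maximum principle,
\begin{equation}\label{upper}
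\psi\le\log M(r)\quad\text{in }\Omega.
\end{equation}

Let $y$ be the first point of $q$ on $\partial G(R)$. By hypothesis it is not the last one, and $|g|$ has positive derivative along $q$ at~$y$. So $y$ is followed by an interval of $q$ on which $|g|>R$ and at whose ends $|g|=R$. The maximum of $|g|$ on this interval is a critical value, so it exceeds $Re^\eta$. At most one lift of $y$ lies on $\Lambda$. Hence we can choose $m\in\{[k/2],[k/2]+1\}$ such that the lift of $y$ on $q_m$ does not lie on~$\Lambda$. Coming from the left, the half-line $q_m$ then remains in $\Omega$ until the end of the lifted interval. So there is a point $w_0\in\Omega\cap q_m$, to the right of $\Gamma$, with $\psi(w_0)>\eta$.

Let $D$ be the component of $\{w:|\im(w-w_0)|<\pi(k-2)\}\setminus\Gamma$ that contains~$w_0$. It does not meet $q_0$, $q_k$ or $\Lambda$, so $D\subset\Omega$. Also, $D$ lies to the right of~$\Gamma$. Hence the vertical line through any $w\in D$ meets $\Gamma$, and so $\dist(w,\Gamma)\le\pi$ by periodicity. By the Beurling--Nevanlinna projection theorem \cite[Chapter~IV]{Nev}, the harmonic measure of $\partial D(w,2\pi)$ at $w$, with respect to $D(w,2\pi)\setminus\Gamma$, is therefore at most an absolute constant $\theta<1$. Thus the function
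\[
\mu(s)=\sup\{\psi(w):w\in D,\ |\im(w-w_0)|\le s\}
\]
satisfies $\mu(s)\le\theta\mu(s+2\pi)$ whenever $s+2\pi<\pi(k-2)$. Iterating this and using \eqref{upper}, we obtain $\eta\le\theta^{k/2-2}\log M(r)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key} in case {\rm(ii)}]
Fix $\kappa\in(\alpha,2)$ and $\beta\in(1,2/\kappa)$, and let $\omega(r)=(\log(e+r))^\kappa$. For a large regular value $R_0$, put
\[
l_i=(\log R_0)^{\beta^i},\qquad i\ge0.
\]
By Lemma~\ref{zeros} and the inequality $\kappa\beta<2$, we can fix $R_0$ so large that the following holds. Whenever $R_1,R_2,\ldots$ are regular values with $\log R_i\in[l_i,l_i+1]$, we have
\begin{equation}\label{levels}
R_i<R_{i+1},\qquad\log R_{i+1}\le N(R_i)\qquad\text{and}\qquad\sum_{i=0}^\infty\frac{\omega(R_{i+1})}{N(R_i)}\le\eps.
\end{equation}
We take $G=G(R_0)$, and we may assume that $G$ contains $D(0,3)$ and any other given disc about~$0$. Below, $C$ denotes constants that do not depend on~$\gamma$.

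Let $\gamma$ be as in the proposition, and put $r=|x|$ and $q=[0,x]$.

\medskip
{\it Choice of the levels.}\; For real $\vartheta$, let $\Phi_\vartheta$ be the derivative of the entire function
\[
t\mapsto g(te^{i\vartheta})\,\ol{g(\bar te^{i\vartheta})}.
\]
It is not identically zero, since otherwise $|g|$ would be constant on a line and (i) would hold. By continuity, $\max_{|t|\le1}|\Phi_\vartheta(t)|$ has a positive lower bound that is independent of~$\vartheta$. Also $|\Phi_\vartheta(t)|\le M(|t|+1)^2$. So, by Jensen's formula, $|g|^2$ has at most $P=C\log M(4r)$ critical points on $q$, where we may take $P\ge1$.

Put $\eta=1/(2P)$. For each $i\ge1$, we can then choose a regular value $R_i$, with $\log R_i\in[l_i,l_i+1]$, such that $|g|$ has no critical value on $q$ in $[R_i,R_ie^\eta]$. Write $\Gamma_i=\Gamma(R_i)$. By Lemma~\ref{ridge} and (G), for $i\ge1$,
\begin{equation}\label{ownwinding}
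\text{points of $\Gamma_i$ on the same lift of $q$ are at most $C(\log r)^\alpha$ periods apart.}
\end{equation}
Let $n\ge0$ be such that $x\in\ol{G(R_{n+1})}\setminus\ol{G(R_n)}$. Then $R_n\le M(r)$, so (G) gives
\begin{equation}\label{nbound}
n+1\le C\log\log(e+r).
\end{equation}

\medskip
{\it Cells.}\; Let $S_i$ be the closed strip between $\Gamma_i$ and $\Gamma_{i+1}$. Let $\sigma_i$ be the arc given by Lemma~\ref{gradient} for $R_i$, $R_{i+1}$ and~$q$. The lifts of $\sigma_i$ are disjoint cross-cuts of $S_i$ and divide it into cells. We number the cells upwards by consecutive integers, with each cell containing its lower cross-cut. Let $\nu_i(w)$ be the number of the cell that contains $w\in S_i$. Then $\nu_i$ is non-decreasing along $\Gamma_i$ and $\Gamma_{i+1}$, and $\nu_i(w+2\pi i)=\nu_i(w)+1$.

Take lifts $\wt\gamma$ of $\gamma$ and $\wt q$ of $q$ that end at the same point $\wt x$; note that $\wt x\in S_n$. For $0\le i\le n$, let $u_i$ and $v_i$ be the last points of $\wt\gamma$ and $\wt q$, respectively, on $\Gamma_i$. In particular, $u_0$ is the initial point of~$\wt\gamma$. Put
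\[
k_i=\frac{W_\gamma(R_{i+1})}{2\pi N(R_i)}.
\]

We claim first that
\begin{equation}\label{claim1}
|\nu_i(w)-\nu_i(u_i)|\le k_i+2,\quad\text{if $w\in S_i$ lies on $\wt\gamma$ after $u_i$.}
\end{equation}
Let $m$ be the least integer greater than $k_i+1$. Let $\delta$ be the lower cross-cut of the cell numbered $\nu_i(u_i)+m$, followed by the part of $\Gamma_{i+1}$ above it. On $\delta$ we have $0<|\hat g|\le R_{i+1}$, and $\arg\hat g$ is non-decreasing. By \eqref{period}, $\arg\hat g$ increases by more than $2\pi N(R_i)k_i=W_\gamma(R_{i+1})$ along $\Gamma_i$ from $u_i$ to the start of~$\delta$. So, by Lemma~\ref{barrier} applied to $G(R_i)$, the part of $\wt\gamma$ after $u_i$ does not meet~$\delta$. This part lies to the right of $\Gamma_i$, so it cannot enter any cell numbered $\nu_i(u_i)+m$ or more. Similarly, the lower cross-cut of the cell numbered $\nu_i(u_i)-m$, followed by the part of $\Gamma_{i+1}$ below it, keeps $\wt\gamma$ out of all lower cells. This proves \eqref{claim1}.

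We claim next that
\begin{equation}\label{claim2}
|\nu_i(w)-\nu_i(v_i)|\le C(\log r)^\alpha,\quad\text{if $w\in S_i$ lies on $\wt q$ after $v_i$.}
\end{equation}
The part of $\wt q$ from $v_i$ onwards meets $S_i$ in a number of intervals. The first starts at $v_i$. Any others start on $\Gamma_{i+1}$, and in that case the first ends on $\Gamma_{i+1}$. By Lemma~\ref{gradient}, $\wt q$ meets at most $1+2\sqrt{\log2r}$ lifts of $\sigma_i$, so $\nu_i$ varies by at most this amount on each interval. Together with \eqref{ownwinding}, this proves \eqref{claim2}.

\medskip
{\it Conclusion.}\; Put $d_i=\nu_i(v_i)-\nu_i(u_i)$. For $i<n$, the number $d_{i+1}$ differs by at most $1$ from $\nu_i(v_{i+1})-\nu_i(u_{i+1})$, since both count periods of $\Gamma_{i+1}$ between the same two points. So, by \eqref{claim1} and \eqref{claim2},
\[
|d_i|\le|d_{i+1}|+k_i+C(\log r)^\alpha,\qquad 0\le i<n.
\]
Taking $w=\wt x$ in both claims, we also have $|d_n|\le k_n+C(\log r)^\alpha$. Since $\wt q$ is horizontal and $\Gamma_0$ is a fixed periodic curve,
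\[
|\Delta_\gamma\arg z|=|\im v_0-\im u_0|\le2\pi|d_0|+C.
\]
Hence
\[
|\Delta_\gamma\arg z|\le\sum_{i=0}^n\frac{W_\gamma(R_{i+1})}{N(R_i)}+C(n+1)(\log r)^\alpha.
\]
By \eqref{levels}, the sum is at most $\eps\sup_RW_\gamma(R)/\omega(R)$. By \eqref{nbound}, the last term is at most $C\omega(r)$. This proves \eqref{keyineq}.
\end{proof}

\section{Proof of Theorem~\ref{winding}}\label{windingproof}

Let $p$ be a common period of $U$ and $V$, and put $h=f^p$. If $f$ satisfies (B), then so does $h$; in this case we replace $f$ by $h$, and so assume that $p=1$. Let $U_j$ and $V_j$ be the Fatou components that contain $f^j(U)$ and $f^j(V)$, with indices taken modulo~$p$. Then $U_j\ne V_j$.

By \eqref{valence}, we can choose $b_j\in V_j$ such that $b_j$ has two distinct preimages in $V_j$ under $h$, has infinitely many preimages under $f$, and is not fixed by~$h$. Let $\varphi_j$ be a continuous branch of $\arg(z-b_j)$ on~$U_j$. As noted in Section~\ref{baker}, it is enough to show that $\varphi_0$ is bounded on bounded sets. Put
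\[
g_j(z)=f(z+b_j)-b_{j+1}.
\]

\medskip
{\it Forward invariant sets.}\; Fix $z_0\in U$ and put $z_n=f^n(z_0)$. For $t$ larger than the hyperbolic distance in $U$ from $z_0$ to $z_p$, let $K_j(t)$ be the union of the open hyperbolic discs in $U_j$ of radius $t$ about the points $z_n$ with $n\equiv j\pmod p$. By the Schwarz--Pick lemma, $K_j(t)$ is connected and
\begin{equation}\label{invariant}
f(K_j(t))\subset K_{j+1}(t).
\end{equation}
As $t\to\infty$, these sets exhaust~$U_j$.

The set $K_j(t)$ is bounded, and $\varphi_j$ is bounded on it. This is clear if $U$ is attracting, since then $K_j(t)$ is relatively compact in~$U_j$. If $U$ is parabolic, then the centres of the discs tend to a point of $\partial U_j$, so by \eqref{koebe} the discs shrink to this point. Thus all but finitely many of them form a connected subset of a Euclidean disc that does not contain~$b_j$, and the same conclusion follows.

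We now check that Proposition~\ref{key} applies to each~$g_j$. If $f$ satisfies (B), then $g_0$ is in case (i). Suppose that $f$ does not satisfy (B). Then no $g_j$ is in case (i), since we saw that this case gives an unbounded level curve. Each $g_j$ satisfies (G), and we may assume that $\alpha\ge1$. To verify (L), put
\[
m(t)=\sup\Big\{|z|:z\in\bigcup_jK_j(t)\Big\}.
\]
Then $m(t)\to\infty$, because $U$ is unbounded. If $a$ is the modulus of some point of $J(f)$, then \eqref{koebe} gives $m(t+1)+a\le e^2(m(t)+a)$. So for every large $s$ there is a value of $t$ with $s/10<m(t)\le s$. Then, for some $j$, the connected set $K_j(t)$ contains $z_j$ and a point of modulus greater than $s/10$, and $|f|\le s$ on it, by \eqref{invariant}. So $f$ satisfies (L), and hence so does each~$g_j$.

Apply Proposition~\ref{key} to each $g_j$, with $\eps=1/8$. We obtain domains $G_j$ containing $z_j-b_j$, where $0\le j<p$, and a function $\omega$ that is the same for all~$j$. Choose $\rho$ such that $\ol{G_j}\subset D(0,\rho)$ for all~$j$.

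Now fix $t$, write $K_j=K_j(t)$, and put
\[
W(r)=\max_j\,\sup\big\{|\varphi_j(z)-\varphi_j(z')|:z,z'\in K_j\cap\ol{D(b_j,r)}\big\},
\qquad A=\sup_{r>0}\frac{W(r)}{\omega(r)}.
\]
The function $W$ is bounded, so $A<\infty$. We shall show that $A$ has a bound that is independent of~$t$. The constants $C_1,C_2,\ldots$ below do not depend on~$t$.

\medskip
{\it Winding far from the origin.}\; Let $x\in K_j\cap\ol{D(b_j,r)}$, with $x-b_j\notin\ol{G_j}$. Join $z_j$ to $x$ by a polygonal arc in $K_j$, translate this arc by $-b_j$, and let $\gamma$ be the part from its last point in~$\ol{G_j}$ onwards. By \eqref{invariant}, $g_j$ has no zeros on $\gamma$, and $W_\gamma(R)\le W(R)$ for all~$R$. So, by \eqref{keyineq}, the value $\varphi_j(x)$ is within $A/8+C_1\omega(r)$ of a value of $\varphi_j$ on $K_j\cap D(b_j,\rho)$. Therefore
\begin{equation}\label{far}
W(r)\le W(\rho)+\tfrac14A+2C_1\omega(r),\qquad r>0.
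\end{equation}

\medskip
{\it Winding near the origin.}\; Choose $R_*$ such that $h$ maps $D(b_j,\rho+1)$ into $D(b_j,R_*)$ for all~$j$. We claim that
\begin{equation}\label{near}
W(\rho)\le\tfrac12W(R_*)+C_2.
\end{equation}
Fix $j$, and translate the plane so that $b_j=0$. Then $h(0)\ne0$ and $h$ has two distinct zeros in~$V_j$. Join $0$ to each of them by a polygonal arc in $V_j$, and let $C_3$ bound the variation of $\arg z$ along these two arcs. Let $C_4$ bound $|\Delta\arg h|$ along all radial segments in $D(0,\rho+1)$ that contain no zero of~$h$. Such a bound exists because $h$ is a polynomial times a zero-free function near the closure of this disc.

Let $x,x'\in K_j\cap D(0,\rho+1)$, with $d=\varphi_j(x')-\varphi_j(x)>0$. Since $K_j$ is open and $\varphi_j$ is continuous, it is enough to bound $d$ when $h$ has no zeros on $[0,x]$ or $[0,x']$. Lift a polygonal arc in $K_j$ from $x$ to~$x'$. Its ends lie on lifts of these two segments, which are horizontal half-lines a distance $d$ apart. Take a subarc $\gamma'$ that joins these half-lines and meets them only at its ends. Together with parts of the half-lines and a vertical segment far to the left, $\gamma'$ bounds a Jordan domain~$\Omega$.

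Consider a lift of one of the two arcs in $V_j$ that starts between the half-lines, at a distance greater than $C_3$ from both. It enters $\Omega$ through the vertical segment. It meets neither the half-lines nor $\gamma'$, so it ends at a zero of $h(e^w)$ in~$\Omega$. Hence $\Omega$ contains at least $2\big((d-2C_3)/(2\pi)-1\big)$ such zeros.

On the other hand, $\arg h(e^w)$ changes by at most $C_4$ along each horizontal side of $\Omega$. It changes by at most $\pi$ along the vertical side, if this is far enough to the left, since $h(0)\ne0$. It changes by at most $W(R_*)$ along $\gamma'$, since $h(K_j)\subset K_j$. So the argument principle gives
\[
2(d-2C_3)-4\pi\le W(R_*)+2C_4+\pi,
\]
which proves \eqref{near}.

\medskip
{\it Conclusion.}\; Combining \eqref{near} with \eqref{far} for $r=R_*$, we obtain $W(R_*)\le\frac12A+C_5$. Then \eqref{near} gives $W(\rho)\le\frac14A+C_6$. So, by \eqref{far} and the fact that $\omega\ge1$,
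\[
W(r)\le\left(\tfrac12A+C_7\right)\omega(r),\qquad r>0.
\]
Thus $A\le\frac12A+C_7$. Since $A$ is finite, it follows that $A\le2C_7$. Letting $t\to\infty$, we deduce that any two values of $\varphi_0$ on $U\cap D(b_0,r)$ differ by at most $2C_7\,\omega(r)$. This proves Theorem~\ref{winding}.\qed

\section{Proofs of Theorems~\ref{main} and~\ref{basins} and Corollary~\ref{count}}\label{mainproof}

\begin{proof}[Proof of Theorem~\ref{basins}]
Let $U$ be a basin that is completely invariant under some iterate, and suppose that $V$ is another basin. Choose $p$ such that $h=f^p$ satisfies $h^{-1}(U)=U$ and $h(V)\subset V$. By Picard's theorem, $U$ is unbounded. Since $V$ is a basin, $h$ is not injective on~$V$. Let $b\in V$. By Proposition~\ref{mustwind}\,(b), a continuous branch of $\arg(z-b)$ on $U$ is unbounded on some bounded set. This contradicts Theorem~\ref{winding}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
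Suppose that $U$ and $V$ are distinct Fatou components, each completely invariant under some iterate of~$f$. Then both are completely invariant under a common iterate~$h$. By Picard's theorem, $h$ is not injective on either of them, so neither is a Siegel disc. By Proposition~\ref{mustwind}\,(a), applied in both orders, neither is a Baker domain. So both are basins, by the classification of periodic Fatou components, and this contradicts Theorem~\ref{basins}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{count}]
Let $X$ be a completely invariant union of finitely many Fatou components. Then $f$ induces a map from the set of these components to itself. This map is surjective, since $f$ omits at most one value and $f^{-1}(X)=X$, so it is a permutation. If $p$ is its order, then every component of $X$ is completely invariant under~$f^p$. By Theorem~\ref{main}, $X$ has at most one component.
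\end{proof}

\section{Open questions}\label{questions}

We end with three questions that our method does not answer.

The restriction $\alpha<2$ in (G) comes from comparing the winding of level curves, estimated in Lemma~\ref{ridge}, with the number of zeros that they enclose, estimated in Lemma~\ref{zeros}. A level curve that winds a great deal should enclose many more zeros than Lemma~\ref{zeros} guarantees, so there may be room for improvement.

\begin{question}
How far can condition (G) be weakened in Theorem~\ref{winding}? Is it enough, for example, that $\log\log M(r,f)=O(r)$?
\end{question}

The proof of Theorem~\ref{winding} exhausts $U$ by bounded forward invariant sets. These are not available in a Baker domain.

\begin{question}
Can a {\tef} of finite order have both a completely invariant Baker domain and a basin?
\end{question}

Functions in the class $\B$ have no Baker domains \cite{EL92}. So, by Theorem~\ref{basins}, if $f\in\B$ has a completely invariant Fatou component, then every other periodic Fatou component is a Siegel disc. Lemma~\ref{surround} does not apply to Siegel discs, since the relevant iterate is injective on them.

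\begin{question}
Can a function in the class $\B$ have both a completely invariant Fatou component and a Siegel disc?
\end{question}

\end{document}
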